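\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Weakly non-Hermitian Coulomb gases]{Bulk scaling limits for weakly non-Hermitian Coulomb gases at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The planar Coulomb gas of $n$ particles at an arbitrary inverse temperature $\beta>0$ is studied in the regime of weak non-Hermiticity, where it occupies a band of width of order $1/n$ about the real axis. It is proven that at each bulk point the rescaled particles converge, without averaging and without passing to subsequences, to a point process in the plane that depends only on $\beta$ and on the local transverse confinement. For the ellipse ensemble this gives a two-parameter family containing the $\mathrm{Sine}_\beta$ processes and the determinantal processes of Fyodorov, Khoruzhenko and Sommers. The limit is characterized as the unique Gibbs state with logarithmic charge fluctuations, and it is translation invariant and mixing at every temperature and every width.
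\end{abstract}

\maketitle

\section{Introduction of the model}

\subsection{Introduction}
The local statistics of particles on the real line with repulsion $\prod_{j<k}|\xi_j-\xi_k|^\beta$ are well understood for all $\beta>0$. In the bulk they are described by the $\mathrm{Sine}_\beta$ process \cite{VV,KS}, and this limit does not depend on the confining potential \cite{BEY,Sh,BFG}. It is a Gibbs state \cite{DHLM} and the unique minimizer of a free energy \cite{EHL}. These results rest on two special features of the line: there are tridiagonal matrix models, and the energy of ordered particles is convex.

Both features are lost for the Coulomb gas in the plane. When $\beta=2$ the gas is determinantal, and its local limits are known in great generality, see \cite{HW,CW} and the references there. For other fixed $\beta$, the local processes are known to be tight \cite{AS,Th} and their limit points to be Gibbs states \cite{Le}, but it is a basic open problem whether they converge. Convergence is tied to the absence of coexisting phases, and at low temperature the gas is expected to crystallize.

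\subsection{The ellipse ensemble at general temperature}
The line and the plane are connected by the probability measures
\begin{equation}\label{ellipse}
\frac1{\mathcal Z}\prod_{j<k}|\zeta_j-\zeta_k|^\beta
\exp\Big\{-\frac{\beta n}{2}\sum_{j=1}^n\Big(\frac{\xi_j^2}{1+\tau}+\frac{\eta_j^2}{1-\tau}\Big)\Big\}\ud^n\xi\,\ud^n\eta,
\end{equation}
where $\zeta_j=\xi_j+i\eta_j$ and $0\le\tau<1$. For $\beta=2$ this is the eigenvalue law of the ellipse ensemble, and two transitions take place as $\tau\to1$. Fyodorov, Khoruzhenko and Sommers \cite{FKS} found that the bulk statistics change when $1-\tau\asymp n^{-1}$, the regime of \emph{weak non-Hermiticity}. Bender \cite{Be} found that the edge statistics change when $1-\tau\asymp n^{-1/3}$, and conjectured that this is universal among models whose spectrum collapses onto a curve.

The gap probabilities of both limits are described in \cite{BL}. Universality of the bulk limit has been proven for trace-constrained ensembles \cite{ACV}, for matrices with smooth independent entries \cite{Os}, and recently for determinantal gases in general almost-Hermitian potentials \cite{Am}. All of this concerns the class $\beta=2$. Ameur and Byun \cite{AB} introduced almost-Hermitian gases for general $\beta$, proved convergence to equilibrium on the global scale, and raised the problem of describing the microscopic limits, which they treated in determinantal cases.

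Here that problem is solved in the bulk for every $\beta>0$, for a class of gases that includes \eqref{ellipse}. Theorem \ref{main} shows that the microscopic limit exists and is universal, and Theorem \ref{unique} characterizes it. For \eqref{ellipse} the limit is a Coulomb gas in a horizontal strip, which may be any number of particle spacings wide. To our knowledge, convergence to a local limit not supported on a line has not been proven before for a Coulomb gas in the plane at any fixed $\beta\neq2$. (On a long cylinder, where the force is that of a one-dimensional Coulomb system and translation symmetry is broken, there are the results of \cite{JLS,AJJ}.)

The difficulty can be described as follows. A strip is one-dimensional on large scales, and an interface between two phases can be placed in about $L$ ways along a length $L$. Phases therefore cannot coexist if an interface costs $o(\log L)$ in energy; this is the classical argument of Landau and Thouless \cite{Tho}, made rigorous for spin chains in \cite{SS}. In our gas, however, displacements of the particles interact like the inverse square of their distance. This is exactly the decay at which the Ising chain does have a phase transition \cite{FS}.

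The proof takes two independent samples and exchanges their particles over a long interval. The exchanged particles are then moved horizontally by a displacement obtained from the balayage of the difference of the exterior charges. This cancels the main part of the energy cost identically. Two terms of order $\log L$ remain. One has a favourable sign, and the other is $o(\log L)$ by the ergodic theorem.

Several ingredients are adapted from earlier work. Displacements that compensate a change of external field were used on the line in \cite{Sh,BFG}. Translation invariance is proven as in \cite{FP,Le}. Lemma \ref{crowd} is a horizontal version of Thoma's averaging method \cite{Th}, and Lemma \ref{locallaw} follows the loop equation method of Bourgade, Mody and Pain \cite{BMP}.

The argument needs a strip of finite width. It does not settle convergence for $n(1-\tau)\to\infty$, nor Bender's edge regime, when $\beta\ne2$.

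\section{Formulation of results}

\subsection{Preliminaries on Gibbs states}
A point $z=x+iy$ is said to lie \emph{over} $I\subset\R$ if $x\in I$. A \emph{configuration} is a counting measure $X=\sum_j\delta_{z_j}$, $z_j=x_j+iy_j$, with finitely many points over each bounded interval. Convergence of configurations is tested against bounded continuous functions that vanish for large $|x|$. A \emph{point process} is a random configuration, and $\|\cdot\|_p$ denotes the $L^p$ norm of a random variable. Put $\jb t=1+|t|$ and
\[
m_j=1+y_j^2,\qquad M_t=\sum_{x_j\in[t,t+1)}m_j^2,\qquad \nu=\sum_j\delta_{x_j}-\ud x .
\]
Let $D$ be the primitive of $\nu$ with $D(0)=0$. Our first condition is
\begin{itemize}
\item[(A1)] $\|M_t\|_p\le C_p$ and $\|D(t)-D(u)\|_p\le C_p\log(2+|t-u|)$ for all $t,u\in\R$ and $p<\infty$.
\end{itemize}
By the Borel--Cantelli lemma, (A1) implies that almost surely
\begin{equation}\label{growth}
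M_t+|D(t)|=\Ord(\jb t^{\eps})\quad\text{for every }\eps>0.
\end{equation}
The Stieltjes transform
\[
G(w)=\int\frac{\ud\nu(t)}{t-w}=\int\frac{D(t)\,\ud t}{(t-w)^2}
\]
is then well defined, and the second condition is
\begin{itemize}
\item[(A2)] $\E|G(w)|\le C/\im w$ whenever $\im w\ge1$.
\end{itemize}
For a bounded interval $I$ with midpoint $x_I$, define the energy
\[
H_I(X)=-\sum_{\substack{j<k\\x_j,x_k\in I}}\log|z_j-z_k|
-\sum_{x_j\in I}\lim_{R\to\infty}\sum_{\substack{x_k\notin I\\|x_k|\le R}}\log\frac{|z_j-z_k|}{|x_I-x_k|}.
\]
The limit exists by \eqref{growth}, because for $z$ over $I$ and large $|x_k|$,
\begin{equation}\label{far}
\log\frac{|z-z_k|}{|x_I-x_k|}=-\frac{x-x_I}{x_k}+\Ord\Big(\frac{(1+y^2)m_k}{x_k^2}\Big).
\end{equation}
Let $\varpi$ be a probability measure on $\R$ which is \emph{sub-Gaussian}, meaning that $\int e^{\gamma y^2}\ud\varpi<\infty$ for some $\gamma>0$. The last condition is
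\begin{itemize}
\item[(A3)] For every bounded interval $I$, given the points not over $I$ and the number of points over $I$, the latter have density proportional to $e^{-\beta H_I}$ with respect to $\prod_j\ud x_j\,\varpi(\ud y_j)$.
\end{itemize}
This density is normalizable by \eqref{far}. A point process satisfying (A1)--(A3) is called an \emph{admissible Gibbs state} for $(\beta,\varpi)$.

\subsection{The interpolating process}

\begin{theorem}\label{unique}
For every $\beta>0$ and every sub-Gaussian $\varpi$ there is, in law, exactly one admissible Gibbs state $Z_{\beta,\varpi}$. It is invariant under horizontal translations. Its tail $\sigma$-algebra is trivial, so it is mixing.
\end{theorem}

For $\alpha\ge0$ we write $Z_{\beta,\alpha}$ for the process with $\varpi=N(0,\alpha^2/\beta)$, where $N(0,0)=\delta_0$.

\subsection{Bulk scaling limits}
Let $V:\R\to\R$ be continuous, with $V(\xi)/\log|\xi|\to\infty$ as $|\xi|\to\infty$. Its equilibrium measure $\mu_V$ is the probability measure on $\R$ that minimizes
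\[
\mathcal I(\mu)=\iint\big(V(\xi)+V(\xi')-\log|\xi-\xi'|\big)\ud\mu(\xi)\ud\mu(\xi').
\]
Let $\lambda_n$ be probability measures on $\R$ that converge weakly to $\lambda$ and satisfy $\sup_n\int e^{\gamma v^2}\ud\lambda_n<\infty$ for some $\gamma>0$. Let $W$ be continuous on $\R^2$, with $0\le W(\xi,v)\le C(1+v^2)$. We consider particles $\zeta_j=\xi_j+iv_j/n$ with law
\begin{equation}\label{model}
\ud\Prob_n=\frac1{\mathcal Z_n}\prod_{j<k}|\zeta_j-\zeta_k|^\beta\prod_{j=1}^ne^{-\beta nV(\xi_j)-W(\xi_j,v_j)}\,\ud\xi_j\,\lambda_n(\ud v_j).
\end{equation}
A Gaussian $\lambda_n$ gives the usual soft confinement, and a uniform $\lambda_n$ gives a channel with hard walls. The function $W$ lets the confinement vary along the axis.

\begin{theorem}\label{main}
Let $\beta>0$ and $E\in\R$. Suppose that, for $\xi$ in a neighbourhood of $E$, the function $V$ is $C^2$, the derivative $\partial_\xi W$ exists and is $\Ord(1+v^2)$, and $\mu_V$ has a continuous density. Suppose that this density has the value $\rho>0$ at $E$. Let $\varpi$ be the law of $\rho v$ when $v$ has law proportional to $e^{-W(E,v)}\lambda(\ud v)$. Then
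\[
Z_n=\{n\rho(\zeta_j-E)\}_{j=1}^n
\]
converges weakly to $Z_{\beta,\varpi}$ as $n\to\infty$, and all its correlation measures converge vaguely.
\end{theorem}

\begin{corollary}\label{cor}
Let $\beta>0$, $|E|<2$ and $\rho=\sqrt{4-E^2}/(2\pi)$. Suppose that $n\rho^2(1-\tau_n)\to\alpha^2<\infty$. Under \eqref{ellipse}, $\{n\rho(\zeta_j-E)\}$ converges weakly to $Z_{\beta,\alpha}$. The law of $Z_{\beta,\alpha}$ is continuous in $\alpha\ge0$. Moreover, $Z_{\beta,0}$ is the $\mathrm{Sine}_\beta$ process of unit intensity, and for $\alpha>0$ the process $Z_{2,\alpha}$ is determinantal with kernel
\[
\frac{e^{-(y_1^2+y_2^2)/(2\alpha^2)}}{2\pi^{3/2}\alpha}\int_{-\pi}^{\pi}e^{-\alpha^2u^2+iu(z_1-\bar z_2)}\ud u .
\]
\end{corollary}

\begin{proof}
Take $V=\xi^2/4$, $W=0$ and a centered Gaussian $\lambda_n$ of variance $2n(1-\tau_n)/(\beta(1+\tau_n))$. Dilating \eqref{model} by $\sqrt{(1+\tau_n)/2}=1+\Ord(1/n)$ gives \eqref{ellipse}. On the microscopic scale this is a dilation tending to the identity and a bounded translation, and neither affects a translation invariant limit. Continuity follows by a diagonal argument, since $\tau_n$ is arbitrary. The two special cases are the known limits from \cite{VV} and \cite{FKS,ACV}; for the first, take $\lambda_n=\delta_0$.
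\end{proof}

\begin{remark}
For even $\beta$, the density \eqref{ellipse} is the squared modulus of a Laughlin wave function. Corollary \ref{cor} thus gives the thermodynamic limit of the particle distribution of the Laughlin state in a channel of arbitrary width.
\end{remark}

\section{Proof of Theorem \ref{unique}}\label{secunique}
This section proves everything except existence, which is obtained in Section \ref{seclimit} without using the present section.

\subsection{Displacements and translation invariance}
For $j\neq k$ put
\begin{equation}\label{omega}
\omega_{jk}=\frac{(y_j-y_k)^2}{|z_j-z_k|^2},\quad\text{so that}\quad
\omega_{jk}\le\min\Big\{1,\frac{2m_jm_k}{1+(x_j-x_k)^2}\Big\}.
\end{equation}
For a $C^1$ function $\psi$ let $q_\psi(x,u)=(\psi(x)-\psi(u))/(x-u)$, with $q_\psi(x,x)=\psi'(x)$. Suppose $\psi$ is real and supported in $I$, with $|\psi'|\le1/2$. Then $T_\psi(z)=z+\psi(x)$ is a bijection of the strip over $I$ and fixes all other points. Its Jacobian with respect to $\ud x\,\varpi(\ud y)$ is $1+\psi'$. With $q=q_\psi(x_j,x_k)$ and $\omega=\omega_{jk}$, it changes the energy of the pair $(z_j,z_k)$ by
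\begin{equation}\label{pair}
-\tfrac12\log\big((1+q)^2(1-\omega)+\omega\big)=-q+\tfrac12q^2+q\omega+\Ord(|q|^3+q^2\omega).
\end{equation}
The difference $H_I(T_\psi X)-H_I(X)$ is the limit as $R\to\infty$ of the sum of \eqref{pair} over unordered pairs lying over $[-R,R]$.

\begin{lemma}\label{stationary}
Every admissible Gibbs state is invariant under horizontal translations.
\end{lemma}

\begin{proof}
Let $P$ be its law and $P_\pm$ the image of $P$ under $T_{\pm\psi}$. By (A3), the sum of the relative entropies of $P_+$ and $P_-$ with respect to $P$ equals
\[
\E\Big[\beta\big(H_I(T_\psi X)+H_I(T_{-\psi}X)-2H_I(X)\big)-\sum_j\log(1-\psi'(x_j)^2)\Big].
\]
The linear terms in \eqref{pair} cancel, so this is at most $C\,\E\sum_{j,k}q_\psi(x_j,x_k)^2$.

Fix $t\in\R$ and take $\psi(x)=t\chi(K^{-1}\log(1+x^2))$, where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $|x|\le|u|$,
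\[
|q_\psi(x,u)|\le CK^{-1}\jb x^{-1/4}\jb u^{-3/4}\mathbf 1_{|x|\le e^K}.
\]
By (A1) the entropies are at most $CK^{-2}\sum_{|k|\le e^K+1}\jb k^{-1}=\Ord(1/K)$. By Pinsker's inequality, $P_+\to P$ in total variation as $K\to\infty$. Over any fixed interval, $T_\psi$ is translation by $t$ once $K$ is large.
\end{proof}

\subsection{Good intervals}
Let $X^1$ and $X^2$ be independent admissible Gibbs states for $(\beta,\varpi)$. Superscripts indicate the configuration to which a quantity refers. Fix $\varphi\in C_c^1(\mathbb C)$ with $\varphi\ge0$, and put
\[
f_t(X)=\exp\Big\{-\sum_j\varphi(z_j-t)\Big\}.
\]
Uniqueness amounts to showing that $\E f_0(X^1)=\E f_0(X^2)$.

Associate with $X$ the three measures
\[
\mathsf p=\sum_jy_j\delta_{x_j},\qquad \Omega=\sum_j\sum_{k\ne j}\omega_{jk}\,\delta_{x_j},\qquad \mathsf f=f_t(X)\,\ud t
\]
on $\R$. They are stationary, and by (A1) and \eqref{omega} their total variations have finite intensity. By the ergodic theorem they have mean densities $\bar{\mathsf p}$, $\bar\Omega$, $\bar{\mathsf f}$, which are translation invariant random variables.

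Put $\eps=1/10$. Given $A\ge1$ and a function $h$ on $[1,\infty)$ decreasing to $0$, call $a\in\R$ \emph{regular} for $X$ if
\begin{itemize}
\item[(R1)] $|x_j-a|>1/A$ for all $j$;
\item[(R2)] $M_t+|D(t)-D(a)|\le A\jb{t-a}^\eps$ for all $t$;
\item[(R3)] for $\mathsf m\in\{\mathsf p,\Omega,\mathsf f\}$ we have $|\bar{\mathsf m}|\le A$, and $|\mathsf m(J)-\bar{\mathsf m}|J||\le h(|J|)|J|$ for all intervals $J$ of length $|J|\ge1$ with $a$ as an endpoint.
\end{itemize}
For large $L$, call $a$ \emph{good} if it is regular for both $X^1$ and $X^2$ and
\begin{equation}\label{good}
\int_1^\infty\min\{1,L/\eta\}\,|(G^1-G^2)(a+i\eta)|\,\ud\eta\le A\log L .
\end{equation}
The probability that $a$ is good does not depend on $a$. By \eqref{growth}, Egorov's theorem, (A2) and Markov's inequality, $A$ and $h$ can be chosen, independently of $L$, so that it is as close to $1$ as we wish.

An interval $I=[a,b]$ is \emph{good} if $a$ and $b$ are good, its length $\ell$ lies in $[L^{1/2},L]$, and $X^1$ and $X^2$ have equally many points over $I$.

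In the next two subsections $I$ is good and the estimates are deterministic. All constants, and the terms $o(\log L)$ as $L\to\infty$, depend only on $A$ and $h$. Write $r=r(x)=\operatorname{dist}(x,\{a,b\})$. The integral over $\R$ of a nonnegative function of $r(x)$ is at most four times its integral over $(0,\infty)$. Sums over particles will be bounded by integrals through the inequality $M_t\le C\jb{r(t)}^\eps$.

We shall also integrate by parts. Suppose a signed measure $\sigma$ satisfies $|\sigma(J)|\le\Theta(|J|)$ for all intervals $J$ with $a$ or $b$ as an endpoint, where $\Theta(u)\le2\Theta(t)$ for $t\le u\le2t$. Then, for $C^1$ functions $g$ with $g\,\Theta(r)\to0$ at infinity,
\begin{equation}\label{parts}
\Big|\int g\,\ud\sigma\Big|\le C\int\Theta(r)\Big(|g'|+\frac{|g|}{\jb r}\Big)\ud x .
\end{equation}
To see this, split $g$ in two by a partition of unity that varies only in the middle third of $I$. Use the primitive of $\sigma$ vanishing at $a$ for the left piece, and the one vanishing at $b$ for the right piece. The same procedure can be applied in both variables of a double integral.

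\subsection{The correcting displacement}
Let $\Delta$ be the primitive of $\nu^1-\nu^2$ that vanishes at $a$. It also vanishes at $b$, so outside $I$ it is determined by the points not over $I$. By (R1) and (R2),
\begin{equation}\label{Delta}
|\Delta|\le Cr^\eps,\qquad \Delta=0\text{ where }r\le1/A .
\end{equation}
Define
\[
U(x)=-\int_{I^c}\log\frac{|x-t|}{|x_I-t|}\,\ud\Delta(t),\qquad
\Psi(x)=-\int\log|x-u|\,\psi'(u)\,\ud u,
\]
where $x\in I$ in the first formula and $\psi$ is given by the next lemma.

\begin{lemma}\label{displacement}
For large $L$ there is a smooth function $\psi$, supported in $I\cap\{r\ge1\}$ and depending only on the points of $X^1$ and $X^2$ not over $I$, such that $|\psi'|\le1/2$ and
\begin{gather}
|\psi^{(i)}|\le C\jb r^{\eps-i},\qquad0\le i\le3,\label{psi1}\\
\int\big(|\psi'|+r|\psi''|\big)\ud x\le C\log L,\label{psi2}\\
\int_I(U-\Psi)\,(\ud\Delta+\psi'\ud x)=\Ord(1).\label{psi3}
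\end{gather}
\end{lemma}

\begin{proof}
Let $S(x)=\sqrt{(x-a)(b-x)}$ on $I$. Let $Q(w)=\sqrt{(w-a)(w-b)}$ off $I$, with $Q(w)\sim w$ at infinity. Put
\[
\Pi(x,t)=\frac{S(x)}{\pi Q(t)(t-x)},\qquad B(x,w)=\frac1{\pi S(x)}\Big(\frac{Q(w)}{w-x}-1\Big).
\]
Differentiation shows that $\partial_x\Pi=\partial_tB$. For $x\in I$ define
\[
\psi_0(x)=-\int_{I^c}\Pi(x,t)\Delta(t)\,\ud t,\quad\text{so that}\quad\psi_0'(x)=\int_{I^c}B(x,t)\,\ud\Delta(t).
\]
We have $S(x)^2\le\ell r(x)$, $Q(t)^2\ge\ell r(t)$ and $|t-x|\ge r(x)+r(t)$. Hence
\[
|\partial_x^i\Pi(x,t)|\le\frac{C\,r(x)^{1/2-i}}{r(t)^{1/2}(r(x)+r(t))},
\]
and \eqref{Delta} gives $|\psi_0^{(i)}|\le Cr^{\eps-i}$. Set $\psi=(1-\chi(r/r_1))\psi_0$ on $I$, with $\chi$ as in Lemma \ref{stationary}. Then \eqref{psi1} holds uniformly in $r_1\ge1$, and $\psi=0$ where $r\le r_1$. We fix $r_1$, depending only on $A$, so large that $|\psi'|\le1/2$.

We turn to \eqref{psi2}. The function $B(x,\cdot)$ is analytic and $\Ord(1/|w|)$ in the half-planes $\re w<a$ and $\re w>b$. For real $t\ne a,b$, Cauchy's formula therefore gives
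\[
B(x,t)\mathbf 1_{I^c}(t)=\frac1{2\pi}\int_\R\Big(\frac{B(x,b+i\eta)}{t-b-i\eta}-\frac{B(x,a+i\eta)}{t-a-i\eta}\Big)\ud\eta .
\]
Differentiate in $t$ and integrate against $-\Delta(t)\ud t$. The double integral converges absolutely by \eqref{Delta}. With $\Gamma=G^1-G^2$ we get
\[
\psi_0'(x)=\frac1{2\pi}\int_\R\big(B(x,b+i\eta)\Gamma(b+i\eta)-B(x,a+i\eta)\Gamma(a+i\eta)\big)\ud\eta .
\]
On both vertical lines,
\[
\int_I\big(|B|+r|\partial_xB|\big)\ud x\le C\min\{1,\ell/|\eta|\}.
\]
Indeed, by scaling and symmetry we may take $I=[0,1]$ and $w=i\eta$. The integrand is then at most $CS(x)^{-1}(1+|\eta|^{1/2}/(x+|\eta|))$ if $|\eta|\le1$, and at most $C/(S(x)|\eta|)$ otherwise. By \eqref{Delta}, $\Gamma$ is bounded on the parts of the lines where $|\eta|\le1$. So \eqref{good} gives \eqref{psi2} for $\psi_0$, and the cutoff changes the integral by $\Ord(1)$.

It remains to prove \eqref{psi3}. For real $t\notin I$, the measure $B(u,t)\ud u$ is the balayage of $\delta_t$ onto $I$ minus the arcsine law of $I$, see \cite[Section II.4]{ST}. Thus $\int_I\log|x-u|B(u,t)\ud u-\log|x-t|$ is constant for $x\in I$. Integrating against $\ud\Delta(t)$ shows that, up to a constant, $U-\Psi$ equals
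\[
\Phi(x)=-\int_I\log|x-u|\,(\psi_0-\psi)'(u)\,\ud u
\]
on $I$. The constant does not contribute, since $\ud\Delta+\psi'\ud x$ has mass zero on $I$. The function $(\psi_0-\psi)'$ is $\Ord(r^{\eps-1})$, is supported where $r\le2r_1$, and has integral zero near each endpoint. Hence $|\Phi|\le C/\jb r$ everywhere and $|\Phi'|\le C/r^2$ for $r\ge3r_1$. Now \eqref{psi1} gives $\int\Phi\psi'\ud x=\Ord(1)$. In $\int_I\Phi\,\ud\Delta$, the region $r\le3r_1$ contains boundedly many particles, and the rest is $\Ord(1)$ by \eqref{Delta} and an integration by parts.
\end{proof}

\subsection{The cost of an exchange}
Let $\hat X^1$ agree with $X^2$ over $I$ and with $X^1$ elsewhere, and define $\hat X^2$ in the opposite way.

\begin{lemma}\label{swap}
$\displaystyle H_I(\hat X^1)+H_I(\hat X^2)-H_I(X^1)-H_I(X^2)\le-\int_IU\,\ud\Delta+o(\log L)$.
\end{lemma}

\begin{proof}
Let $\sigma=X^1-X^2$. Interactions within $I$ cancel, and the left side equals
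\[
-\int_IU\,\ud\Delta+\frac12\iint_{x\in I,\,t\notin I}\log\Big(1+\frac{(y-v)^2}{(x-t)^2}\Big)\ud\sigma(x+iy)\,\ud\sigma(t+iv).
\]
Here $|x-t|\ge r(x)+r(t)\ge2/A$. Replacing $\log(1+s)$ by $s$ makes an error of at most
\[
C\int_0^\infty\!\!\int_0^\infty\frac{\jb u^\eps\jb{s}^\eps}{(1+u+s)^4}\,\ud u\,\ud s=\Ord(1).
\]
Expand $(y-v)^2$. In the term with $y^2$, the integral $\int_{I^c}(x-t)^{-2}\ud\Delta(t)$ is $\Ord(r(x)^{\eps-2})$ by \eqref{Delta}, so this term is $\Ord(1)$. The same argument applies to $v^2$. With $\mathsf p=\mathsf p^1-\mathsf p^2$, what remains is
\begin{equation}\label{dipole}
-\int_I\int_{I^c}\frac{\ud\mathsf p(t)\,\ud\mathsf p(x)}{(x-t)^2}.
\end{equation}
Consider the part with $t<a$. Put $P_+(u)=\mathsf p((a,a+u])$ and $P_-(u)=\mathsf p([a-u,a))$. These vanish for $u\le 1/A$, and $P_\pm(u)=(\bar{\mathsf p}+o(1))u$ as $u\to\infty$ by (R3). At $x=a+u$ the inner integral is $g(u)=2\int_0^\infty P_-(s)(u+s)^{-3}\ud s$. Thus $g(u)=(\bar{\mathsf p}+o(1))/u$ and $g'(u)=-(\bar{\mathsf p}+o(1))/u^2$, and
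\[
\int_0^\ell g\,\ud P_+=g(\ell)P_+(\ell)-\int_0^\ell g'P_+\,\ud u=\bar{\mathsf p}^2\log\ell+o(\log L).
\]
The part with $t>b$ gives the same. So \eqref{dipole} equals $-2\bar{\mathsf p}^2\log\ell+o(\log L)$, and the main term is not positive.
\end{proof}

\begin{lemma}\label{transport}
Let $\hat X$ be $\hat X^1$ or $\hat X^2$, and let $\hat\nu$ be its measure $\nu$. Then
\[
H_I(T_{\pm\psi}\hat X)-H_I(\hat X)=\mp\int\Psi\,\ud\hat\nu+\frac12\int\Psi\psi'\,\ud x+o(\log L),
\]
and $\sum_j\log(1\pm\psi'(x_j))=\Ord(1)$, the sum being over the points of $\hat X$.
\end{lemma}

\begin{proof}
It suffices to treat the upper sign. The exchange preserves the number of points over $I$, so \eqref{parts} applies to $\hat\nu$ with $\Theta(t)=C\jb t^\eps$. By \eqref{psi1}, both $\sum_j\psi'(x_j)=\int\psi'\ud\hat\nu$ and $\sum_j\psi'(x_j)^2$ are $\Ord(1)$. This proves the second claim, and allows us to include diagonal terms in the sums of $q$ and $q^2$ below.

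Write $q=q_\psi$ and $\varrho=\max\{\jb{r(x)},\jb{r(u)}\}$. Then
\begin{equation}\label{symbol}
|\partial_x^i\partial_u^kq(x,u)|\le C\jb{r(x)}^{-i}\jb{r(u)}^{-k}\varrho^{\eps-1},\qquad i,k\in\{0,1\}.
\end{equation}
If $|x-u|\le\varrho/2$, this follows from \eqref{psi1} because $q$ is the mean of $\psi'$ between $x$ and $u$. Otherwise it follows by differentiating the quotient. The error terms in \eqref{pair} therefore sum to at most
\[
C\iint\Big(\varrho^{5\eps-3}+\frac{\varrho^{4\eps-2}}{1+(x-u)^2}\Big)\ud x\,\ud u=\Ord(1).
\]
Three terms of \eqref{pair} remain. In the first two we write $\sum_j\delta_{x_j}=\ud x+\hat\nu$.

\emph{The linear term.} By \eqref{parts} and \eqref{symbol},
\[
\Big|\iint q\,\ud\hat\nu\,\ud\hat\nu\Big|\le C\iint\big(\jb{r(x)}\jb{r(u)}\varrho\big)^{\eps-1}\ud x\,\ud u=\Ord(1).
\]
For large $R$ and $|x|<R$,
\[
\int_{-R}^Rq(x,u)\,\ud u=\Psi(x)+\psi(x)\log\frac{R+x}{R-x}.
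\]
The integral of $q$ over $[-R,R]^2$ is $2\int\psi(x)\log\frac{R+x}{R-x}\ud x$, which tends to $0$. Hence
\[
-\frac12\sum_{j,k}q(x_j,x_k)=-\int\Psi\,\ud\hat\nu+\Ord(1).
\]

\emph{The quadratic term.} The function $q^2$ satisfies \eqref{symbol} with $\varrho^{2\eps-2}$ in place of $\varrho^{\eps-1}$. By \eqref{parts}, its integrals against $\ud\hat\nu\,\ud\hat\nu$ and $\ud\hat\nu\,\ud u$ are at most $C\iint\jb{r(x)}^{\eps-1}\varrho^{2\eps-2}\ud x\,\ud u=\Ord(1)$. By Plancherel's theorem, $\iint q^2\ud x\,\ud u=2\int\Psi\psi'\ud x$. Hence
\[
\frac14\sum_{j,k}q(x_j,x_k)^2=\frac12\int\Psi\psi'\ud x+\Ord(1).
\]

\emph{The term $q\omega$.} By \eqref{psi1} and \eqref{symbol},
\[
|q(x,u)-\psi'(x)|\le C\jb{r(x)}^{\eps-3/2}|x-u|^{1/2}.
\]
Also $\jb{r(u)}\le\jb{r(x)}\jb{x-u}$. By \eqref{omega}, replacing $q(x_j,x_k)$ by $\psi'(x_j)$ in $\sum_{j\ne k}q(x_j,x_k)\omega_{jk}$ makes an error of at most
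\[
C\int\jb r^{3\eps-3/2}\ud x\int\jb s^{\eps-3/2}\ud s=\Ord(1).
\]
Now only points $z_j$ over $I$ occur. For these, the points not over $I$, in either configuration, contribute at most $Cm_j\jb{r(x_j)}^{\eps-1}$ to $\sum_k\omega_{jk}$. Up to $\Ord(1)$ we are left with $\int\psi'\ud\Omega$, where $\Omega$ is $\Omega^1$ or $\Omega^2$. Since $\int\psi'\ud x=0$, we may subtract $\bar\Omega\,\ud x$. Then (R3), \eqref{parts}, \eqref{psi1} and \eqref{psi2} give, for every $r_0\ge1$,
\[
\Big|\int\psi'\ud\Omega\Big|\le C\int h(r)\big(r|\psi''|+|\psi'|\big)\ud x\le Cr_0^\eps+Ch(r_0)\log L .
\]
As $h(r_0)\to0$ when $r_0\to\infty$, this is $o(\log L)$.
\end{proof}

Put $\tilde X^1=T_\psi\hat X^1$ and $\tilde X^2=T_{-\psi}\hat X^2$. The measure $\hat\nu^1-\hat\nu^2$ equals $\ud\Delta$ on $I^c$ and $-\ud\Delta$ on $I$. By Fubini's theorem and $\int\psi'\ud x=0$, we have $\int_{I^c}\Psi\,\ud\Delta=\int_IU\psi'\ud x$. The main terms in Lemmas \ref{swap} and \ref{transport} therefore add up to
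\[
-\int_IU\,\ud\Delta-\int_IU\psi'\ud x+\int_I\Psi\,\ud\Delta+\int_I\Psi\psi'\ud x,
\]
which is $\Ord(1)$ by \eqref{psi3}. We conclude that
\begin{equation}\label{cost}
H_I(\tilde X^1)+H_I(\tilde X^2)\le H_I(X^1)+H_I(X^2)+o(\log L).
\end{equation}

\subsection{Counting interfaces}
\begin{proof}[Proof of Theorem \ref{unique}, apart from existence]
Suppose that $\E f_0(X^1)<\E f_0(X^2)$. Since $\E\bar{\mathsf f}=\E f_0$ and the two samples are independent, there are $c\in\R$ and $\kappa>0$ such that
\[
\mathcal A=\{\bar{\mathsf f}^1<c-\kappa,\ \bar{\mathsf f}^2>c+\kappa\}
\]
has positive probability. Choose $A$ and $h$ so that, for some $p_0>0$ and all large $L$, the probability that $\mathcal A$ holds and a given point is good is at least $p_0$. Constants may now depend on all of these data and on $\varphi$ and $\beta$.

\emph{Good intervals are not too rare.} Let $\mathcal G$ be the set of good points of $[0,L]$ if $\mathcal A$ holds, and the empty set otherwise. By (R2), the integer valued function $D^1-D^2$ takes at most $CL^\eps$ values on $\mathcal G$. By the Cauchy--Schwarz inequality, the pairs in $\mathcal G^2$ at which it takes equal values have measure at least $|\mathcal G|^2/(CL^\eps)$. The expectation of this is at least $p_0^2L^{2-\eps}/C$, whereas the pairs at distance less than $L^{1/2}$ have measure at most $2L^{3/2}$. So there is a deterministic interval $I=[a,b]$, of length $\ell\ge L^{1/2}$, such that
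\begin{equation}\label{notrare}
\Prob[\mathcal E]\ge L^{-\eps}/C,\qquad\mathcal E=\mathcal A\cap\{I\text{ is good}\}.
\end{equation}

\emph{The exchange creates an interface.} Let $\mathcal B_a$ be the set of configurations $X$ with
\[
\int_{a-t}^af_u(X)\,\ud u<ct<\int_a^{a+t}f_u(X)\,\ud u\quad\text{for all }t\in[K,\ell/2].
\]
We claim that $\tilde X^1\in\mathcal B_a$ on $\mathcal E$, if $K$ is a large constant independent of $L$. For $u<a-C$ we have $f_u(\tilde X^1)=f_u(X^1)$. For $u\in I$, (R2) and \eqref{psi1} give
\[
|f_{u+\psi(u)}(\tilde X^1)-f_u(X^2)|\le C\jb{r(u)}^{2\eps-1},
\]
because $\Ord(\jb r^\eps)$ points are involved and each is moved by $\Ord(\jb r^{\eps-1})$ relative to $u$. After a change of variables, the two integrals for $\tilde X^1$ are thus $\mathsf f^1([a-t,a])+\Ord(1)$ and $\mathsf f^2([a,a+t])+\Ord(t^{2\eps})$. The claim follows from (R3).

\emph{Interfaces are too likely.} Condition on the points of $X^1$ and $X^2$ not over $I$ and on the numbers of points over $I$, and suppose these data are compatible with $\mathcal E$. Then $\psi$ is fixed, and $(X^1,X^2)\mapsto(\tilde X^1,\tilde X^2)$ is a bijection of the conditional state space. On $\mathcal E$, its Jacobian is bounded below by Lemma \ref{transport}. By (A3) and \eqref{cost}, it decreases the conditional density by at most a factor $L^{o(1)}$. It maps $\mathcal E$ into $\{X^1\in\mathcal B_a\}$. Changing variables and removing the conditioning gives
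\[
\Prob[X^1\in\mathcal B_a]\ge L^{-o(1)}\,\Prob[\mathcal E]\ge L^{-\eps-o(1)},
\]
by \eqref{notrare}. On the other hand, $\mathcal B_a$ and $\mathcal B_{a+t}$ are disjoint for $K\le t\le\ell/2$. By Lemma \ref{stationary},
\[
\Prob[X^1\in\mathcal B_a]\le2K/\ell\le2KL^{-1/2}.
\]
This is a contradiction for large $L$. By symmetry, $\E f_0(X^1)=\E f_0(X^2)$ for every $\varphi$, so the two laws coincide.

Finally, a tail event is determined by the points not over $I$, for every $I$. Conditioning on a tail event of positive probability thus preserves (A3), and it only changes the constants in (A1) and (A2). By uniqueness it does not change the law, so the event has probability one.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{seclimit}
It has to be shown that $Z_n$ is tight and that its limit points are admissible Gibbs states. Section \ref{seccrowd} bounds the local number of particles, Section \ref{secloop} proves a local law, and Section \ref{secpass} passes to the limit.

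After an affine change of variables we may assume that $E=0$ and $\rho=1$. The points of $Z_n$ are then $z_j=x_j+iy_j=n\xi_j+iv_j$. Fix $\delta>0$ such that the local hypotheses hold on a neighbourhood of $[-3\delta,3\delta]$, put $N=\delta n$, and let $n$ be large. With $\mu_n=n^{-1}\sum_j\delta_{\xi_j}$, a standard argument given in the appendix shows that
\begin{equation}\label{macro}
\mu_n\to\mu_V\text{ in probability},\qquad\Big\|n^{-2}\sum_jm_j\Big\|_p\to0\text{ for all }p<\infty .
\end{equation}

\subsection{A bound on the number of particles}\label{seccrowd}

\begin{lemma}\label{crowd}
For every $p<\infty$, $\|M_a\|_p\le C_p$ uniformly in $n$ and $|a|\le N$.
\end{lemma}

\begin{proof}
For $s\ge2$, the harmonic measure of $[-N,N]$ seen from $\pm is$ is
\[
\kappa_s(\ud t)=\frac{s}{\pi(t^2+s^2)}\sqrt{\frac{N^2+s^2}{N^2-t^2}}\,\ud t .
\]
It is symmetric, and $\int t^2\ud\kappa_s=s\sqrt{N^2+s^2}-s^2\le sN$. The Green function $g$ of the complement of $[-N,N]$ with pole at infinity satisfies $g(\pm is)\le s/N$. For every $\zeta\in\mathbb C$, the function $w\mapsto\log|\zeta+w|-g(w)$ is subharmonic and bounded above on this complement. Hence
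\begin{equation}\label{submean}
\int\log|\zeta+t|\,\kappa_s(\ud t)\ge\max_\pm\log|\zeta\pm is|-s/N .
\end{equation}

Fix $j$ and the other particles. For $z=x+iy$ put
\[
\Lambda(z)=\sum_{k\ne j}\log|z-z_k|-nV(x/n),
\]
and let $n_j(z)$ be the number of $k\ne j$ with $|x_k-x|\le1$ and $|y_k|\le|y|$. Choose $C_0$ with $\lambda_n([-C_0,C_0])\ge1/2$ for all $n$. Let $|y'|\le C_0$ and $s=C_0+2+5|y|$. Then
\[
\max_\pm|x+iy'-z_k\pm is|\ge\max\{|z-z_k|,\,2+4|y|\}.
\]
This is at least $2|z-z_k|$ for the particles counted by $n_j(z)$. For $|x|\le2N$, \eqref{submean} and Taylor's formula for $V$ therefore give
\[
\int\Lambda(x+t+iy')\,\kappa_s(\ud t)\ge\Lambda(z)+n_j(z)\log2-Cs .
\]
By Jensen's inequality,
\begin{equation}\label{jensen}
2^{\beta n_j(z)}e^{\beta\Lambda(z)}\le e^{Cs}\int e^{\beta\Lambda(x+t+iy')}\kappa_s(\ud t).
\end{equation}

Let $\phi(x)=1/(1+(x-a)^2)$ and $m=\E\sum_j\phi(x_j)$. On $|t|\le N/2$ the density of $\kappa_s$ is at most $Cs^2/(t^2+s^2)$, and the rest of $\kappa_s$ has mass at most $4s/N$. So $\phi*\kappa_s\le Cs^2\phi+4s/N$.

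Multiply \eqref{jensen} by $\phi(x)e^{|y|}$ and integrate against $\ud x\,\lambda_n(\ud y)\lambda_n(\ud y')$ over $|x|\le2N$, $|y'|\le C_0$. The factor $e^{-W}$ is at most $1$ everywhere and is bounded below when $|y'|\le C_0$, so it can be inserted on both sides at the cost of a constant. Integrating over the other particles and summing over $j$, we obtain
\begin{equation}\label{palm}
\E\sum_{|x_j|\le2N}\phi(x_j)2^{\beta n_j(z_j)}e^{|y_j|}\le C(m+1)\int e^{C|y|}\lambda_n(\ud y)\le C(m+1).
\end{equation}

Over any unit interval, at most $K+1$ particles have $n_j(z_j)\le K$, since the one among them with the largest $|y_j|$ counts all the others. Thus
\[
m\le C(K+1)+C2^{-\beta K}(m+1)+n/N^2 .
\]
Taking $K$ large gives $m\le C$. If $z_j$ has the largest $|y_j|$ over $[a,a+1)$, then
\[
M_a^p\le(n_j(z_j)+1)^pm_j^{2p}\le C_p2^{\beta n_j(z_j)}e^{|y_j|}.
\]
The lemma now follows from \eqref{palm}.
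\end{proof}

\subsection{The local law}\label{secloop}
For $\im w>0$ put $s_n(w)=V'(0)+\sum_j(x_j-w)^{-1}$.

\begin{lemma}\label{locallaw}
For every $p<\infty$ and every fixed $w$ with $\eta=\im w\ge1$,
\[
\limsup_{n\to\infty}\|s_n(w)-i\pi\|_p\le C_p/\eta ,
\]
where $C_p$ does not depend on $w$.
\end{lemma}

\begin{proof}
Let $\chi_0$ be smooth, supported in $[-\delta,\delta]$ and equal to $1$ near $0$, with $0\le\chi_0\le1$. For small complex $\epsilon$ put
\[
\theta_\epsilon(\xi)=\frac{1-\chi_0(\xi)}{\xi-\epsilon},\qquad F_\epsilon(\xi)=\frac{\chi_0(\xi)}{\xi-\epsilon}=\frac1{\xi-\epsilon}-\theta_\epsilon(\xi).
\]
For non-real $\epsilon$ and every probability measure $\mu$,
\begin{equation}\label{algebra}
2\int F_\epsilon V'\ud\mu-\iint q_{F_\epsilon}\ud\mu\,\ud\mu=\Big(V'(0)+\int\frac{\ud\mu(\xi)}{\xi-\epsilon}\Big)^2+c(\mu,\epsilon),
\end{equation}
where
\[
c(\mu,\epsilon)=\iint q_{\theta_\epsilon}\ud\mu\,\ud\mu+2\int\big((V'-V'(0))F_\epsilon-V'(0)\theta_\epsilon\big)\ud\mu-V'(0)^2 .
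\]
As $\epsilon\to0$ along a non-real ray, the integrands in $c$ stay bounded, and they converge uniformly away from $\xi=0$ to real limits. Also $\mu_V$ has no atoms.

For $\mu=\mu_V$ the left side of \eqref{algebra} vanishes, because its real and imaginary parts are first variations of $\mathcal I$. Let $\epsilon\to0$ along the positive imaginary axis. The square then has the real limit $-c(\mu_V,0)$, while the imaginary part of the bracket tends to $\pi\rho=\pi$. Hence $c(\mu_V,0)=\pi^2$. By \eqref{macro}, $c(\mu_n,w/n)\to\pi^2$ in every $L^p$.

Put $\phi(x)=n^{-1}F_{w/n}(x/n)=\chi_0(x/n)/(x-w)$. The density \eqref{model} is absolutely continuous in each $x_j\in[-N,N]$. Integration by parts gives
\begin{equation}\label{loop}
\E[Y\mathcal L]=-\E\sum_j\phi(x_j)\partial_{x_j}Y
\end{equation}
for smooth $Y$ that is bounded together with its first derivatives, where
\begin{align*}
\mathcal L={}&\frac\beta2\sum_{j\ne k}q_\phi(x_j,x_k)(1-\omega_{jk})+\sum_j\phi'(x_j)\\
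&-\sum_j\phi(x_j)\Big(\beta V'(\xi_j)+\frac1n\partial_\xi W(\xi_j,y_j)\Big).
\end{align*}
Let $\mathcal P=s_n(w)^2+\pi^2$. By \eqref{algebra} for $\mu_n$, we have $\mathcal P=-2\mathcal L/\beta+\mathcal R$ with
\begin{align*}
|\mathcal R|\le{}&|c(\mu_n,w/n)-\pi^2|+\sum_{j\ne k}|q_\phi(x_j,x_k)|\,\omega_{jk}\\
&+C\sum_j\Big(|\phi'(x_j)|+\frac{|\phi(x_j)|m_j}n\Big).
\end{align*}
We claim that $\|\mathcal R\|_p\le C_p/\eta+o(1)$. Note that
\[
|q_\phi(x,u)|\le|x-w|^{-1}|u-w|^{-1}+Cn^{-2}.
\]
For the single sum, the claim therefore follows from Lemma \ref{crowd} and Minkowski's inequality. By \eqref{omega}, the double sum is at most
\[
\frac C{n^2}\sum_{j\ne k}\omega_{jk}+4\sum_{|x_j-w|\le N/2}\frac{m_j}{|x_j-w|^2}\sum_k\frac{m_k}{1+(x_j-x_k)^2}.
\]
The first term is bounded. It tends to $0$ in probability by \eqref{macro}, since $\omega_{jk}\le2(m_j+m_k)/(tn)^2$ when $|\xi_j-\xi_k|\ge t$. In the second term, the particles with $|x_k|>N$ contribute at most $Cn^{-2}\sum_km_k$ to the inner sum. So \eqref{macro}, Lemma \ref{crowd} and the inequalities of H\"older and Minkowski bound its norm by $C_p\sum_{a\in\mathbb Z}|a-w|^{-2}\le C_p/\eta$. This proves the claim.

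For an integer $p\ge1$, take $Y=\mathcal P^{p-1}\bar{\mathcal P}^p$ in \eqref{loop}. Since $|\phi|\le1/\eta$ and $\sum_j|x_j-w|^{-2}\le|s_n|/\eta$,
\[
\Big|\sum_j\phi(x_j)\partial_{x_j}Y\Big|\le C_p|\mathcal P|^{2p-2}\frac{|s_n|^2}{\eta^2}\le C_p|\mathcal P|^{2p-2}\frac{|\mathcal P|+\pi^2}{\eta^2}.
\]
By H\"older's inequality, $u=\|\mathcal P\|_{2p}$ satisfies $u^2\le u\|\mathcal R\|_{2p}+C_p(u+\pi^2)/\eta^2$. Hence $u\le C_p/\eta+o(1)$. Finally $|s_n-i\pi|\le|\mathcal P|/\pi$, because $\im s_n>0$.
\end{proof}

\subsection{Passage to the limit}\label{secpass}
\begin{proof}[Proof of Theorem \ref{main}, and of existence in Theorem \ref{unique}]
By Lemmas \ref{crowd} and \ref{locallaw}, the pairs $(Z_n,s_n(i))$ are tight. Take a convergent subsequence, realized so that it converges almost surely to $(X,s(i))$. By Lemma \ref{crowd} and \eqref{macro},
\begin{equation}\label{tail}
\limsup_{n\to\infty}\E\sum_{|x_k|>R}m_k/x_k^2\le C/R .
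\end{equation}
Hence $s_n(w)$ converges in probability to
\[
s(w)=s(i)+\sum_{z_j\in X}\Big(\frac1{x_j-w}-\frac1{x_j-i}\Big),
\]
and $\im s(w)=\sum_j\im (x_j-w)^{-1}$. By Fatou's lemma, $X$ satisfies $\|M_t\|_p\le C_p$, and $\|s(w)-i\pi\|_p\le C_p/\im w$ for $\im w\ge1$.

\emph{Condition} (A1). Let $\ell=b-a\ge2$ and $r=\operatorname{dist}(x,\{a,b\})$. The indicator of $(a,b]$ differs from its Poisson integral at height $1$ by at most $C\min\{1/\jb r,\ell/r^2\}$. Therefore
\[
\Big\|D(b)-D(a)-\frac1\pi\im\int_{a+i}^{b+i}(s(w)-i\pi)\,\ud w\Big\|_p\le C_p\log\ell .
\]
Deform the contour into the polygonal path through $a+i\ell$ and $b+i\ell$. This shows that the integral also has norm at most $C_p\log\ell$.

\emph{Condition} (A2). The function $G$ is now defined, and $G'=s'$. Both $G(i\eta)$ and $s(i\eta)-i\pi$ tend to $0$ in probability as $\eta\to\infty$. So $G=s-i\pi$, which gives (A2). It also shows that
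\begin{equation}\label{pv}
s(i)=\lim_{R\to\infty}\sum_{z_j\in X,\,|x_j|\le R}\frac1{x_j-i}.
\end{equation}

\emph{Condition} (A3). By consistency it suffices to treat an exhausting sequence of intervals $I$. We may thus assume that $X$ almost surely has no point over the endpoints of $I$, nor over the points $\pm R$ used below. For finite $n$, the conditional density with respect to $\prod_j\ud x_j\,\lambda_n(\ud y_j)$ is proportional to
\[
\prod_{j<k}|z_j-z_k|^\beta\prod_je^{\beta\Lambda_n(z_j)-W(x_j/n,y_j)},
\]
where
\[
\Lambda_n(z)=\sum_{x_k\notin I}\log\frac{|z-z_k|}{|x_I-x_k|}-nV(x/n)+nV(x_I/n).
\]
The factors with $|x_k|\le R$ converge locally uniformly to those in $e^{-\beta H_I}$, and they grow polynomially in $y$. By \eqref{far}, the rest of $\Lambda_n(z)$ is
\[
-(x-x_I)\Big(V'(0)+\sum_{|x_k|>R}\frac1{x_k}\Big)+\Ord\Big((1+y^2)\sum_{|x_k|>R}\frac{m_k}{x_k^2}+\frac1n\Big).
\]
The bracket multiplying $x-x_I$ equals
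\[
s_n(i)-\sum_{|x_k|\le R}\frac1{x_k-i}+\Ord\Big(\sum_{|x_k|>R}x_k^{-2}\Big).
\]
By \eqref{tail} and \eqref{pv}, the rest of $\Lambda_n$ is thus bounded by $1+y^2$ times a quantity that tends to $0$ in probability as first $n\to\infty$ and then $R\to\infty$. The measures $\lambda_n$ converge weakly and are uniformly sub-Gaussian. It follows that the conditional laws converge weakly, in probability, to the laws in (A3). Testing against bounded continuous functions gives (A3) for $X$.

So $X$ is an admissible Gibbs state for $(\beta,\varpi)$. Every sub-Gaussian $\varpi$ arises in this way, from $V=\xi^2/4$, $W=0$ and a suitable constant sequence $\lambda_n$. This completes the proof of Theorem \ref{unique}. By uniqueness, the whole sequence $Z_n$ converges to $Z_{\beta,\varpi}$. The moment bounds of Lemma \ref{crowd} give convergence of the correlation measures.
\end{proof}

\appendix
\section{}
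\begin{proof}[Proof of \eqref{macro}]
We have $|\zeta_j-\zeta_k|\ge|\xi_j-\xi_k|$, and $\int e^{-W(\xi,v)}\lambda_n(\ud v)$ is bounded below. So $\mathcal Z_n$ is at least $e^{-Cn}$ times the partition function on the line, which equals $\exp\{-\frac\beta2n^2\mathcal I(\mu_V)+o(n^2)\}$ by \cite[Theorem 2.6.1]{AGZ}.

For $0<t<1$, define $\mathcal I_t$ like $\mathcal I$, but with the bounded continuous kernel
\[
\min\{1/t,\ V(\xi)+V(\xi')-\log(|\xi-\xi'|+t)\}.
\]
Since $|\zeta_j-\zeta_k|\le(|\xi_j-\xi_k|+t)e^{(|v_j|+|v_k|)/(nt)}$, the unnormalized density in \eqref{model} is at most
\[
\exp\Big\{-\frac\beta2\Big(n^2\mathcal I_t(\mu_n)-\frac nt\Big)\Big\}\prod_je^{-\beta V(\xi_j)+\beta|v_j|/t}.
\]
The kernels increase as $t\downarrow0$. By the growth of $V$, any sequence of measures along which $\mathcal I_t$ stays bounded as $t\downarrow0$ is tight. Hence $\inf_F\mathcal I_t\to\inf_F\mathcal I$ for every closed set $F$ of probability measures, and
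\[
\limsup_{n\to\infty}\frac1{n^2}\log\E\Big[\mathbf 1_F(\mu_n)\,e^{\frac\gamma2\sum_jv_j^2}\Big]\le-\frac\beta2\Big(\inf_F\mathcal I-\mathcal I(\mu_V)\Big).
\]
If $\mu_V\notin F$ the right side is negative, which gives the first claim. Taking $F$ to be the whole space gives $\Prob_n[\sum_jv_j^2>un^2]\le e^{-(\gamma u/2-o(1))n^2}$ uniformly in $u>0$, which gives the second.
\end{proof}

\end{document}
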